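# Near-Optimal Degree for Stochastic Matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each edge of a known graph is realized independently with probability at least $p$. We show that every edge-weighted graph has a subgraph of maximum degree $O\big((\frac1{\varepsilon p}+\frac1{\varepsilon^2})\log\frac1\varepsilon\big)$ that preserves a $1-\varepsilon$ fraction of the expected maximum matching weight. The best previous bound was $O(\frac1{\varepsilon^2p}+\frac1{\varepsilon^3})$, for unweighted graphs. We also prove a lower bound of $\varepsilon^{-2+o(1)}$ for unweighted bipartite graphs. Together with the known $\Omega(\frac1{\varepsilon p})$ lower bound, this determines the optimal degree for all $p\le1/2$, up to a factor subpolynomial in $1/\varepsilon$.

## 1. Introduction

Let $G=(V,E)$ be a finite simple graph with weights $w_e\ge0$. Each edge $e$ is *realized* independently with probability $p_e\ge p>0$. For $H\subseteq E$, let $\operatorname{val}(H)$ be the expected maximum weight of a matching of realized edges of $H$. The non-adaptive stochastic matching problem [4] asks for a subgraph $H$ of small maximum degree for which $\operatorname{val}(H)/\operatorname{val}(G)$ is large.

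### Previous results

| Reference | Ratio | Maximum degree | Weighted |
|---|---|---|---|
| Assadi, Khanna, Li [2] | $1/2+\delta_0$; $0.52$ for small $p$ | $O(\log(1/p)/p)$ | no |
| Assadi, Bernstein [1] | $2/3-\varepsilon$ | $O_\varepsilon(\log(1/p)/p)$ | no |
| Behnezhad, Derakhshan, Hajiaghayi [7] | $1-\varepsilon$ | quasipolynomial in $1/p$ | no |
| Behnezhad, Derakhshan [6] | $1-\varepsilon$ | $O_{\varepsilon,p}(1)$, not polynomial in $1/p$ | yes |
| Derakhshan, Saneian [9] | $0.68$ | $O(1/p)$ | yes |
| Azarmehr, Behnezhad, Ghafari, Rubinfeld [3] | $1-\varepsilon$ | $(1/p)^{O_\varepsilon(1)}$ | no |
| Behnezhad [5] | $1-\varepsilon$ | $O(\frac1{\varepsilon^2p}+\frac1{\varepsilon^3})$ | no |

The state of the art is [5], from November 2026. Its main theorem gives degree $O(\log(1/\varepsilon)/(\varepsilon^4p))$, and the table shows the sharper bound from its appendix. That paper also gives the lower bound $\Omega(1/(\varepsilon p))$.

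### New results

**Theorem 1.** Let $0<\varepsilon\le1/2$. Every weighted graph has a subgraph $H$ with $\operatorname{val}(H)\ge(1-\varepsilon)\operatorname{val}(G)$ and maximum degree
$$O\!\left(\Big(\frac1{\varepsilon p}+\frac1{\varepsilon^2}\Big)\log\frac1\varepsilon\right).$$
Such an $H$ can be found with high probability in time polynomial in the input size, $1/\varepsilon$ and $1/p$.

This improves the best bound of [5] by a factor $\Omega(\varepsilon^{-1}/\log(1/\varepsilon))$ for every $p$. For weighted graphs, it raises the ratio achievable with degree $O(1/p)$ from $0.68$ to any constant below $1$.

The exponent in the term $\varepsilon^{-2}$ cannot be lowered.

**Theorem 2.** There are constants $c,C,\varepsilon_0>0$ with the following property. For all $\varepsilon\le\varepsilon_0$ and $p\le1/2$ there is an unweighted bipartite graph, with all $p_e=p$, in which every $H$ with $\operatorname{val}(H)\ge(1-\varepsilon)\operatorname{val}(G)$ has maximum degree at least
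$$c\left(\frac1{\varepsilon p}+\frac{2^{-C\sqrt{\log(1/\varepsilon)}}}{\varepsilon^2}\right).$$

The first term is due to [5], and the second is new. The remaining gap between Theorems 1 and 2 is a factor $O(\log(1/\varepsilon))$ when $p\le\varepsilon$, and $2^{O(\sqrt{\log(1/\varepsilon)})}$ for all $p\le1/2$.

Our method also applies to the sample-and-union algorithm of [8] on weighted graphs. For unweighted graphs, a slightly sharper form of the next bound is given in [5].

**Theorem 3.** Let $H$ be the union of maximum weight matchings, chosen by a fixed rule, of $R$ independent simulated realizations of $G$. Then $\mathbb E\operatorname{val}(H)\ge(1-\varepsilon)\operatorname{val}(G)$ for a suitable
$$R=O\Big(\frac{\log^2(1/\varepsilon)}{\varepsilon^2p}+\frac{\log(1/\varepsilon)}{\varepsilon^3}\Big).$$

### Method and credit

As in [8], we start from the edge marginals of an optimal matching. We replace them by a vector $x+c$ on a sparse graph $H$, where $x$ can be attained by realized edges and $c$ is a spread-out fractional matching (Section 2).

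We then put prices on the vertices, so that the best matching for the price-reduced weights leaves each vertex unmatched with at least a prescribed probability. The key inequality says that few edges can then have large reduced weight (Section 3). Hence $c$ is worth little more than the prices of the vertices it uses. We raise the prescribed probabilities in $O(\log(1/\varepsilon))$ doubling steps, which gives the stated dependence on $\varepsilon$ (Section 4).

Two ideas come from [5]: bounding the total covariance of the unmatched vertices by an alternating-path argument, and calibrating vertex offsets with a potential. We prove a version of the covariance bound for each weight threshold, and use it to bound reduced weights directly.

**Notation.** For an edge vector $x$, write $x(v)=\sum_{e\ni v}x_e$. Write $a^+=\max(a,0)$. A vector $x\ge0$ is *attainable in $H$* if some random matching $M$ of realized edges of $H$ has $\Pr(e\in M)=x_e$ for all $e$. If $q$ is attainable in $G$ and $0\le x\le q$ is supported on $H$, then $x$ is attainable in $H$: discard edges at random.

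In Sections 2–4 we assume $\varepsilon\le1/10$ and prove ratio $1-O(\varepsilon)$, which suffices after rescaling $\varepsilon$. Put
$$\Lambda=\frac{2+\ln(1/\varepsilon)}p .$$

## 2. The subgraph

**Lemma 4.** Let $q\in\mathbb R_{\ge0}^E$ satisfy $q(v)\le1$ for all $v$, and let $D\ge2$ be an integer. One can compute in polynomial time a set $H\subseteq E$, numbers $\lambda_v\in[0,1/D]$, and vectors $x,c\ge0$ supported on $H$ such that:

1. $\deg_H(v)\le D+4$ for all $v$, and $\deg_H(v)\ge D-4$ whenever $\lambda_v>0$;
2. $x\le q$, and $c_{uv}=\max(\lambda_u,\lambda_v)$ for all $uv\in H$;
3. $x(v)+c(v)\le1+4/D$ for all $v$, and $w\cdot(x+c)\ge w\cdot q$.

*Proof.* Discard the edges with $q_e=0$. Lower a parameter $\sigma$ continuously from $1$ towards $0$, keeping $h_e=\min(1,q_e/\sigma)$ on every edge that is not yet frozen. When $h(v)$ first reaches $D$, set $\lambda_v=\sigma$ and freeze all edges at $v$. If this never happens, set $\lambda_v=0$.

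For $e=uv$, put $\ell_e=\max(\lambda_u,\lambda_v)$ and $x_e=(q_e-\ell_e)^+$. At the end of the process, $q_e=x_e+\ell_eh_e$, and $x_e>0$ implies $h_e=1$. Also $h(v)\le D$, with equality if $\lambda_v>0$. In that case $D\lambda_v\le\sum_{e\ni v}\ell_eh_e\le1$.

We round $h$ by the method of Beck and Fiala [11]. While some coordinate is fractional, form the following linear program over $[0,1]^E$:

- all currently integral coordinates are fixed;
- at each vertex with at least five fractional edges, $h(v)$ and $\sum_{e\ni v}\ell_eh_e$ must keep their original values;
- the objective is to maximize $\sum_ew_e\ell_eh_e$.

The current $h$ is feasible. If it has $n$ fractional coordinates, there are at most $4n/5$ vertex equations. An optimal extreme point therefore has fewer than $n$ fractional coordinates. Move to it and repeat.

The equations at a vertex are dropped only when it has at most four fractional edges. So in total $h(v)$ changes by at most $4$, and $\sum_{e\ni v}\ell_eh_e$ changes by at most $4/D$. The objective never decreases. For the final $h$, take $H=\{e:h_e=1\}$ and $c_e=\ell_eh_e$. ∎

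## 3. The key inequality

Fix any $H\subseteq E$ and put $A=\operatorname{val}(H)$. Let $g\in\mathbb R^H$ satisfy $g\le w$. Its entries may be negative.

To break ties, fix $\eta>0$ and give each realized edge $e\in H$ the *value* $g_e-\zeta_e$, where the $\zeta_e$ are independent and uniform on $[0,\eta]$. This defines a random configuration $\omega$ with independent coordinates $\omega_e$, each either a value or "absent". Constants in $O(\eta)$ may depend on the instance and the parameters, but not on $g$ or $\eta$.

Let $M(\omega)$ be the matching of maximum value, $f(\omega)\ge0$ its value, and $F(\omega)$ its set of unmatched vertices. Almost surely this matching is unique, and the same holds after deleting or resampling any edges. Write $\omega-u$ for $\omega$ with the edges at $u$ deleted, and $\omega-e$ for $\omega$ with $e$ deleted. Put
$$r_v=\Pr(v\in F(\omega)).$$

**Lemma 5.** The following hold almost surely.

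(a) If $\tilde\omega$ differs from $\omega$ only at the edge $e$, then $|F(\omega)\triangle F(\tilde\omega)|\le2$. The two sets are equal unless $e\in M(\omega)\cup M(\tilde\omega)$.

(b) $|F(\omega)\setminus F(\omega-u)|\le1$.

*Proof.* Every component of the symmetric difference of the two optimal matchings contains an edge on which the configurations differ. Otherwise we could switch that component in both matchings. This would preserve the sum of their values, contradicting uniqueness.

In (a) there is therefore at most one component, and it contains $e$. In (b) there is at most one component, and it is a path with one end at $u$. Only the ends of a path change their matched status. ∎

The proof uses only uniqueness, so the lemma also applies to the modified configurations below.

**Proposition 6.** Suppose that $r_v\ge\varepsilon$ for every $v$.

(a) We have
$$\sum_{uv\in H}(r_u+r_v)\,g_{uv}^+\le\Big(48\Lambda+\frac{16}\varepsilon\Big)A+O(\eta).$$

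(b) Let $k\ge2\Lambda/\varepsilon$ be an integer. Let $b_u$ be the $k$-th largest entry of $g$ among the edges at $u$, with $b_u=0$ if $\deg_H(u)<k$. Then
$$\sum_ur_ub_u^+\le\frac{32A}{\varepsilon k}+O(\eta).$$

*Proof.* For $\theta\ge0$, let $\nu(\theta)$ be the expected maximum cardinality of a matching of realized edges of $H$ with $w_e>\theta$. The greedy matching, built in order of decreasing weight, contains a maximal matching of these edges for every $\theta$. Hence
$$\int_0^\infty\nu(\theta)\,d\theta\le2A.\tag{1}$$

Fix $\theta\ge\eta$ and write $\nu=\nu(\theta)$. Call an edge *heavy* if $g_e>\theta$, and *light* otherwise. Since $g\le w$, any random matching of realized heavy edges has expected size at most $\nu$. Define
$$N(u)=\{v:uv\in H,\ g_{uv}>2\theta\},\qquad T_u=\sum_{v\in N(u)}r_v .$$
A realized light edge has value at most $\theta$. A realized edge from $u$ to $N(u)$ has value greater than $\theta$.

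Call $u$ *cheap* if $f(\omega-u)\ge f(\omega)-\theta$, and put
$$Y_u=\mathbf 1[u\text{ is cheap}]\cdot|F(\omega)\cap N(u)|.$$
Obtain $\omega'$ from $\omega$ by resampling all light edges, and obtain $\omega^\circ$ by deleting all light edges. In Steps 1 and 2, $\omega^*$ denotes either of these.

**Step 1: if $u\in F(\omega^*)$, then $u$ is cheap.**

This is clear if $u\in F(\omega)$. Otherwise $u$ is an end of a path in $M(\omega)\triangle M(\omega^*)$. Follow this path from $u$ until its first light edge, or to its end if it has none. Delete that light edge, if there is one, from the matching that contains it. Then exchange the preceding edges between the two matchings.

The exchanged edges are heavy, so they have the same values in both configurations. We obtain a matching of $\omega-u$ and a matching of $\omega^*$ whose total value is at least $f(\omega)+f(\omega^*)-\theta$. The second has value at most $f(\omega^*)$, so $u$ is cheap.

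**Step 2: a covariance bound.** We show that
$$\sum_{u,v}\big|\operatorname{Cov}\big(\mathbf 1[u\in F(\omega^*)],\mathbf 1[v\in F(\omega)]\big)\big|\le4\nu.\tag{2}$$

Let $X=(X_1,\dots,X_n)$ be the coordinates of $\omega$ at the heavy edges $e_1,\dots,e_n$, and let $X'$ be an independent copy. Obtain $X^{[i]}$ from $X$ by replacing the first $i$ coordinates with those of $X'$. Obtain $X^{(i)}$ by replacing only coordinate $i$.

Let $\phi(X)$ and $\psi(X)$ be the indicator vectors of $F(\omega^*)$ and $F(\omega)$, with the light coordinates suppressed in the notation. The light coordinates of the two configurations are independent, so $\phi(X')$ is independent of $\psi(X)$. The standard resampling identity (see [13]) follows:
$$
\begin{aligned}
\operatorname{Cov}(\phi_u,\psi_v)&=\sum_i\mathbb E\big[(\phi_u(X^{[i-1]})-\phi_u(X^{[i]}))\,\psi_v(X)\big]\\
&=\frac12\sum_i\mathbb E\big[(\phi_u(X^{[i-1]})-\phi_u(X^{[i]}))\,(\psi_v(X)-\psi_v(X^{(i)}))\big].
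\end{aligned}
$$
The first line telescopes, and the second follows by exchanging $X_i$ and $X_i'$.

By Lemma 5(a), both difference vectors have $\ell_1$-norm at most $2$. The second is nonzero with probability at most $2\Pr(e_i\in M(\omega))$. Summing absolute values over $u$ and $v$ gives at most $4\sum_i\Pr(e_i\in M(\omega))\le4\nu$. This proves (2).

Steps 1 and 2 give numbers $Z_u^*\ge0$ with
$$\Pr(u\in F(\omega^*))\,T_u\le\mathbb E\big[\mathbf 1[u\in F(\omega^*)]\,Y_u\big]+Z_u^*,\qquad\sum_uZ_u^*\le4\nu.\tag{3}$$

**Step 3: $\Pr(Y_u\ge j)\le(1-p)^{j-1}$ for $j\ge1$.**

If $u$ is cheap, no edge from $u$ to $F(\omega-u)\cap N(u)$ is realized, since such an edge would give $f(\omega)>f(\omega-u)+\theta$. If $Y_u\ge j$, this set has at least $j-1$ vertices by Lemma 5(b). The set is independent of the edges at $u$, which proves the claim.

**Step 4: $\sum_u\mathbb EY_u\le4\nu/p$.**

Call an edge $e=uv$ with $g_e>2\theta$ *wanted* if $f(\omega-u-v)\ge f(\omega-e)-\theta$. This event is independent of $\omega_e$. If a wanted edge is realized, then $f(\omega)>f(\omega-e)$, so $e\in M(\omega)$. The expected number of wanted edges is therefore at most $\nu/p$.

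Suppose that $u$ is cheap and $v\in F(\omega)\cap N(u)$. Then $uv$ is wanted in each of the following cases:

- $v\in F(\omega-u)$, as witnessed by $M(\omega-u)$;
- $u$ is not covered by a heavy edge of $M(\omega)$, as witnessed by $M(\omega)$ with any edge at $u$ removed.

By Lemma 5(b), $Y_u$ is thus at most the number of wanted edges at $u$, plus one if a heavy edge of $M(\omega)$ covers $u$. Summing gives $\sum_u\mathbb EY_u\le2\nu/p+2\nu\le4\nu/p$.

**Step 5: two bounds on $T_u$.**

Take $\omega^*=\omega'$ in (3), so that $\Pr(u\in F(\omega'))=r_u$. With $j_0=\lceil\ln(1/\varepsilon)/p\rceil$, Step 3 gives
$$\mathbb E\big[\mathbf 1[u\in F(\omega')]\,Y_u\big]\le r_uj_0+\sum_{j>j_0}(1-p)^{j-1}\le r_uj_0+\frac\varepsilon p\le r_u\Lambda .$$
Hence
$$\sum_ur_u(T_u-\Lambda)^+\le4\nu.\tag{4}$$

Call $u$ *busy* if $\Pr(u\in F(\omega^\circ))<1/2$. The matching $M(\omega^\circ)$ covers at most $2\nu$ vertices in expectation, so at most $4\nu$ vertices are busy. By (4), their values $T_u$ sum to at most $4\nu\Lambda+4\nu/\varepsilon$.

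For the other vertices, use (3) with $\omega^*=\omega^\circ$, together with Step 4. Their values $T_u$ sum to at most $2(4\nu/p+4\nu)\le8\Lambda\nu$. Therefore
$$\sum_{uv\in H}(r_u+r_v)\,\mathbf 1[g_{uv}>2\theta]=\sum_uT_u\le\Big(12\Lambda+\frac4\varepsilon\Big)\nu.\tag{5}$$

**Step 6: integration.**

Integrating (5) over $\theta\ge\eta$ and using (1) proves (a).

If $\eta\le\theta<b_u/2$, then $T_u\ge\varepsilon k$, so $T_u-\Lambda\ge\varepsilon k/2$. Integrating (4) gives $\frac{\varepsilon k}4\sum_ur_ub_u^+\le8A+O(\eta)$, which is (b). ∎

## 4. Proofs of the upper bounds

### 4.1 Prices

Keep $H$, $A$ and $\eta$ as in Section 3. For prices $t\in\mathbb R_{\ge0}^V$, define the reduced weights $g^t_{uv}=w_{uv}-t_u-t_v$, and let $\omega^t$ be the corresponding configuration. For $z\in\mathbb R^H_{\ge0}$ with $z(v)<1-\varepsilon$ for all $v$, put
$$\Phi(z,t)=\mathbb Ef(\omega^t)+(1-\varepsilon)\sum_vt_v+z\cdot g^t,\qquad\Psi(z)=\min_{t\ge0}\Phi(z,t).$$
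The minimum exists because $\mathbb Ef(\omega^t)$ is continuous and nonnegative, while $t_v$ has the positive coefficient $1-\varepsilon-z(v)$ in the remaining terms. Taking $t=0$ shows that $\Psi(0)\le A$.

**Lemma 7.** Let $t$ minimize $\Phi(z,\cdot)$. Put $g=g^t$ and $r_v=\Pr(v\in F(\omega^t))$.

(a) $r_v\ge\varepsilon+z(v)$ for all $v$. In particular, Proposition 6 applies to $g$.

(b) $\Psi(z')\le\Psi(z)+(z'-z)\cdot g$ whenever $\Psi(z')$ is defined.

(c) Suppose that $x$ is attainable in $H$, that $c\in\mathbb R_{\ge0}^H$, that $x(v)+c(v)\le1+\varepsilon$ for all $v$, and that $z\le c/2$. Then
$$(1-2\varepsilon)\,w\cdot(x+c)\le\Psi(z)+c\cdot g^++O(\eta).$$

*Proof.* (a) Almost surely, the right derivative of $f(\omega^t)$ in $t_v$ is $-\mathbf 1[v\notin F(\omega^t)]$. The difference quotients are bounded by $1$ in absolute value. So the right derivative of $\Phi$ in $t_v$ is $r_v-\varepsilon-z(v)$, and it is nonnegative at a minimizer.

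(b) This is the inequality $\Psi(z')\le\Phi(z',t)$.

(c) Put $\kappa=1-2\varepsilon$. We have
$$\kappa\,w\cdot(x+c)=\kappa\,g\cdot x+\kappa\sum_vt_v\big(x(v)+c(v)\big)+\kappa\,g\cdot c .$$
The first term is at most $\mathbb Ef(\omega^t)+O(\eta)$, since $x$ is attainable and $f\ge0$. The second is at most $(1-\varepsilon)\sum_vt_v$. The third is at most $z\cdot g+c\cdot g^+$, since $0\le\kappa c-z\le c$. ∎

### 4.2 Proof of Theorem 1

Let $q$ be attainable in $G$. Set
$$J=\lceil\log_2(1/\varepsilon)\rceil,\qquad k=\Big\lceil\frac{192\Lambda}\varepsilon+\frac{32J+64}{\varepsilon^2}\Big\rceil,\qquad D=2k+4,$$
and take $H,\lambda,x,c$ from Lemma 4. The maximum degree of $H$ is at most $2k+8$, as required. The vector $x$ is attainable in $H$, and $x(v)+c(v)\le1+\varepsilon$ for all $v$. We claim that
$$A=\operatorname{val}(H)\ge(1-3\varepsilon)\,w\cdot q.\tag{6}$$

Put $\alpha_j=2^{j-J-2}$ for $0\le j\le J$. Then $\alpha_0\le\varepsilon$, $\alpha_J=1/4$, and $\sum_{i<j}\alpha_i=\alpha_j-\alpha_0$.

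We define vectors $z^0=0,z^1,\dots,z^J$. Given $z^j$, let $g^j$ and $r^j$ be as in Lemma 7 for a minimizer of $\Phi(z^j,\cdot)$. Each vertex $u$ with $\lambda_u>0$ has at least $2k$ edges in $H$. It selects the $k$ of them with smallest $g^j$ and adds $\alpha_j\lambda_u$ to each. Let $z^{j+1}$ be $z^j$ plus all these additions.

By construction,
$$z^j_{uv}\le\frac{\lambda_u+\lambda_v}4\le\frac{c_{uv}}2,\qquad z^j(u)\ge k\lambda_u(\alpha_j-\alpha_0).$$
The first inequality gives $z^j(v)<1-\varepsilon$, so each $\Psi(z^j)$ is defined. Since $k\lambda_u\alpha_0\le\varepsilon$, the second inequality and Lemma 7(a) give
$$r_u^j\ge k\lambda_u\alpha_j.\tag{7}$$

Let $b_u^j$ be the number $b_u$ of Proposition 6(b) for $g^j$. Every edge selected by $u$ in step $j$ has reduced weight at most $b_u^j$. Lemma 7(b), inequality (7) and Proposition 6(b) give
$$\Psi(z^{j+1})-\Psi(z^j)\le\sum_uk\alpha_j\lambda_u(b_u^j)^+\le\sum_ur_u^j(b_u^j)^+\le\frac{32A}{\varepsilon k}+O(\eta).$$
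Thus $\Psi(z^J)\le A+32JA/(\varepsilon k)+O(\eta)$.

For $j=J$, inequality (7) gives $c_{uv}\le\lambda_u+\lambda_v\le4(r_u^J+r_v^J)/k$. By Proposition 6(a),
$$c\cdot(g^J)^+\le\frac{192\Lambda+64/\varepsilon}k\,A+O(\eta).$$
Lemma 7(c) and the choice of $k$ now yield
$$(1-2\varepsilon)\,w\cdot q\le(1-2\varepsilon)\,w\cdot(x+c)\le(1+\varepsilon)A+O(\eta).$$
Letting $\eta\to0$ proves (6).

Let $q^*_e$ be the probability that $e$ belongs to the maximum weight matching of the realization of $G$, with ties broken by a fixed rule. Then $w\cdot q^*=\operatorname{val}(G)$, so taking $q=q^*$ proves the existence statement.

For the algorithm, put $\delta=\varepsilon p/(2|E|)$. Let $\hat q$ be the empirical marginals from $O(\delta^{-2}\log(2|E|/\gamma))$ simulated realizations. With probability at least $1-\gamma$, we have $|\hat q_e-q^*_e|\le\delta$ for all $e$. In that case $q_e=(\hat q_e-\delta)^+$ defines an attainable vector. Since $\operatorname{val}(G)\ge p\max_ew_e$, it satisfies $w\cdot q\ge(1-\varepsilon)\operatorname{val}(G)$. The algorithm applies Lemma 4 to this $q$. The prices are used only in the analysis. ∎

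### 4.3 Proof of Theorem 3

Put $\tau=\varepsilon^2/(24\Lambda+8/\varepsilon)$. Suppose that $x$ and $c$ satisfy the hypotheses of Lemma 7(c) with $z=0$, and that $c_e\le\tau$ for all $e$. Since $r_u+r_v\ge2\varepsilon$, Proposition 6(a) gives $c\cdot g^+\le\varepsilon A+O(\eta)$. Hence
$$\operatorname{val}(H)\ge(1-3\varepsilon)\,w\cdot(x+c).\tag{8}$$

Let $\hat q$ be the average of the indicator vectors of the $R$ sampled matchings. Call $e$ *small* if $q^*_e<\tau/4$. Call a vertex *overloaded* if the sum of $\hat q_e-q^*_e$ over its small edges exceeds $\varepsilon$.

Set $x_e=q_e^*$ on the edges of $H$ that are not small. Set $c_e=\hat q_e$ on each small edge that has $\hat q_e\le\tau$ and no overloaded endpoint. Set all other entries to zero. These vectors satisfy the hypotheses of (8).

Take $R=\lceil C\ln(1/\varepsilon)/\tau\rceil$ with $C$ a large constant. An edge that is not small is missing from $H$ with probability at most $e^{-R\tau/4}\le\varepsilon$.

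For a small edge $e$, condition on the $i$-th matching containing $e$. The other $R-1$ matchings remain independent. By the Chernoff and Hoeffding bounds, $c_e$ is set to zero with conditional probability at most $e^{-\Omega(R\tau)}+2e^{-\Omega(R\varepsilon^2)}\le\varepsilon$.

Thus $\mathbb E(x_e+c_e)\ge(1-\varepsilon)q^*_e$ for every edge. Taking expectations in (8) completes the proof. ∎

## 5. Proof of the lower bound

In this section all weights are $1$ and all edge probabilities equal $p\le1/2$.

We will attach private leaves to certain vertices. Such a vertex is *active* if none of its leaf edges is realized. Since $1-p\ge1/2$, we can choose the number of leaves so that the probability of being active lies in any prescribed interval $[\delta_0,2\delta_0]\subseteq(0,1]$.

### 5.1 The term $1/(\varepsilon p)$

This bound is from [5]. We include a proof for completeness.

Take $n$ vertices, each active with probability $\delta\in[3\varepsilon,6\varepsilon]$, and join all of them to $\lfloor\delta n\rfloor$ hubs. As $n\to\infty$, with high probability all but $o(n)$ active vertices can be matched to hubs. So $\operatorname{val}(G)=(1-o(1))n$.

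Suppose that $H$ has maximum degree $\Delta\le1/(12\varepsilon p)$. Counting the inactive vertices, and the realized edges of $H$ between hubs and active vertices, gives
$$\operatorname{val}(H)\le(1-\delta)n+\delta n\cdot\Delta p\delta\le(1-\delta/2)n\le(1-3\varepsilon/2)n .$$
For large $n$, this is less than $(1-\varepsilon)\operatorname{val}(G)$.

### 5.2 The construction for the second term

The graph has three parts. *Switches* turn random fluctuations into a random vector $y$. *Gates* evaluate linear threshold functions of $y$. *Links* between gates carry labels, and only links labelled $y$ are useful. The use of a sphere and inner products follows Behrend [12] and constructions of Ruzsa–Szemerédi graphs [10, 14].

Put $s=\lfloor1/p\rfloor$, so that $1/2\le ps\le1$. Let $d$ be a sufficiently large integer with $s\le2^{d^4}$, and put
$$L=2^d,\qquad m=L^d=2^{d^2},\qquad K=Ls,\qquad\mathcal Y=\{0,\dots,L-1\}^d .$$
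Choose $\rho$ so that $S=\{y\in\mathcal Y:\|y\|_2^2=\rho\}$ has at least $m/(dL^2)$ elements.

Index the $d^2$ binary digits of $y\in\mathcal Y$ by pairs $\beta=(j,i)$, so that $y_j=\sum_{i=0}^{d-1}2^iy_{(j,i)}$. For a coefficient vector $a\in\{0,\dots,2L-1\}^d$ and $\beta=(j,i)$, put $a[\beta]=2^ia_j$ and $a^*=\sum_\beta a[\beta]$. Then $\langle a,y\rangle=\sum_\beta a[\beta]\,y_\beta$ and $a^*\le2dL^2$.

**Switches.** For each $\beta$, switch $\beta$ is a complete bipartite graph with sides $0$ and $1$, each of size $N$. The value of $N$ is fixed below. All switch vertices are active with the same probability in $[1/4,1/2]$.

**Gates.** There is a gate $(\sigma,a,\tau)$ for every $\sigma\in\{0,1\}$, $a\in\{0,\dots,2L-1\}^d$ and $\tau\in\{0,\dots,2dL^2\}$. It consists of:

- $K$ plain *items*, and $Ka[\beta]$ further items of type $\beta$ for each $\beta$;
- $K(\tau+1)$ *agents*;
- $ms^2$ *ports*, each active with the same probability $\delta\in[\frac1{ms},\frac2{ms}]$.

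Every agent and port is joined to every item of its gate. Every item of type $\beta$ is joined to all of side $\sigma$ of switch $\beta$.

**Links.** Gates $(1,a,\tau)$ and $(0,b,\tau')$ are *linked* if $a-b\in S$ and $\tau+\tau'=a^*-\rho$. In that case we join every port of one to every port of the other, and give these link edges the label $a-b$.

Let $I$ be the total number of items, and set $N=(LI)^2$. There are $m2^{O(d)}$ gates, so $I\le ms\,2^{O(d)}$. The number $n$ of vertices other than the private leaves therefore satisfies
$$\operatorname{val}(G)\le n\le(ms)^22^{O(d)}.$$

The graph is bipartite. Give colour $\sigma$ to side $\sigma$ of each switch. In a gate $(\sigma,a,\tau)$, give colour $\sigma$ to the agents and ports and colour $1-\sigma$ to the items.

**Lemma 8.** There is an absolute constant $C_0$ such that every subgraph $H$ of maximum degree $\Delta\le(ms)^22^{-C_0d}$ satisfies
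$$\operatorname{val}(H)\le\Big(1-\frac{2^{-C_0d}}{ms}\Big)\operatorname{val}(G).$$

*Proof.* Asymptotic notation refers to $d\to\infty$ and is uniform in $p$.

**The switches.** For $y\in\mathcal Y$, let $\mathcal E_y$ be the event that, in every switch $\beta$, side $y_\beta$ has at least $I$ more active vertices than the other side. These events are disjoint. In a given switch, the two counts differ by less than $I$ with probability $O(I/\sqrt N)=O(1/L)$. There are $d^2$ switches, so by symmetry
$$\Pr(\mathcal E_y)\ge\frac1{2m}.\tag{9}$$
Fix $y\in S$ and condition on $\mathcal E_y$.

**The gates.** In a gate $(\sigma,a,\tau)$, call the items of type $\beta$ *taken* if $y_\beta=\sigma$. Call all other items *remaining*. There are $K(R+1)$ remaining items, where
$$R=a^*-\langle a,y\rangle\ \text{ if }\sigma=1,\qquad R=\langle a,y\rangle\ \text{ if }\sigma=0 .$$
Call the gate *open* if $R\le\tau$, and *closed* otherwise.

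Suppose that two linked gates $(1,a,\tau)$ and $(0,b,\tau')$ are both open. Adding their inequalities gives $\langle a-b,y\rangle\ge\rho$. Both $a-b$ and $y$ have squared norm $\rho$, so $a-b=y$.

Conversely, for each $b\in\mathcal Y$, put $a=b+y$. The gates $(1,a,a^*-\langle a,y\rangle)$ and $(0,b,\langle b,y\rangle)$ are linked and open. This gives $m$ disjoint pairs of linked open gates.

**A cover.** Consider the following pairs $(P,Q)$ of vertex sets.

| For each | $P$ | $Q$ |
|---|---|---|
| switch $\beta$ | active vertices of side $1-y_\beta$, and all taken items of type $\beta$ | active vertices of side $y_\beta$ |
| open gate | remaining items | agents |
| closed gate | agents and active ports | remaining items |

All these sets are disjoint, and each $P$ is completely joined to its $Q$ in $G$. Let $U$ consist of all the sets $P$, all inactive switch vertices and all inactive ports.

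The set $U$ covers every realized leaf edge. It contains side $1-y_\beta$ of each switch and all taken items, so it covers all other edges at switches. It contains all items of each open gate, and all agents and ports of each closed gate. Thus the only realized edges not covered by $U$ are link edges between active ports of open gates, and these have label $y$.

Let $e_y$ be the number of link edges of $H$ with label $y$. Let $W$ count those that are realized and have two active ends. The realization of $H$ has maximum matching size at most $|U|+W$, and
$$\mathbb E[W\mid\mathcal E_y]=e_y\delta^2p\le\frac{4e_y}{m^2s^3}.$$

**A matching in $G$.** Let $\mathcal G$ be the event that every gate has at most $K$ active ports and every $P$ can be matched into its $Q$ by realized edges. We show that $\Pr(\mathcal G\mid\mathcal E_y)=1-o(1)$.

The number of active ports in a gate has mean at most $2s$, so it exceeds $K$ with probability $e^{-\Omega(L)}$. If no gate exceeds $K$, then every pair satisfies $|P|\le|Q|$ and $|Q|\ge K$. Condition on all leaf edges, and pad $P$ to size $|Q|$. By Hall's theorem and a union bound, a given pair fails with probability at most
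$$2\sum_{i\ge1}\big(|Q|^2e^{-p|Q|/2}\big)^i=e^{-\Omega(L)}.$$
Here we used $p|Q|\ge L/2$ and $\log(1/p)=O(d^4)$. There are only $2^{O(d^2)}$ gates and pairs, so the claim follows.

On $\mathcal G$, match each $P$ into its $Q$, and match each inactive vertex to one of its leaves. This matching has $|U|$ edges and avoids all active ports of open gates.

We extend it using the $m$ disjoint pairs of linked open gates. A binomial variable with mean at least the integer $s$ is at least $s$ with probability at least $1/2$. So, with probability at least $1/4$, both gates of a given pair have at least $s$ active ports. When they do, choose $s$ in each, and take the isolated edges of the realized bipartite graph between the chosen ports. Their expected number is
$$s^2p(1-p)^{2s-2}\ge\frac{s}{2e^2}.$$
The total number $X$ of these edges satisfies $X\le ms$ and $\mathbb E[X\mid\mathcal E_y]\ge ms/60$. Hence $\mathbb E[X\mathbf 1_{\mathcal G}\mid\mathcal E_y]\ge ms/100$ for large $d$.

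**The loss.** Let $\Gamma\ge0$ be the difference between the maximum matching sizes of the realizations of $G$ and $H$. On $\mathcal E_y\cap\mathcal G$ we have $\Gamma\ge X-W$. By (9) and $\sum_ye_y\le n\Delta$,
$$\operatorname{val}(G)-\operatorname{val}(H)\ge\frac1{2m}\sum_{y\in S}\mathbb E[\Gamma\mid\mathcal E_y]\ge\frac{|S|s}{200}-\frac{2n\Delta}{m^3s^3}.$$
If $\Delta\le|S|m^3s^4/(800n)$, the right side is at least $|S|s/400$. The lemma now follows from $|S|\ge m2^{-O(d)}$ and $\operatorname{val}(G)\le n\le(ms)^22^{O(d)}$. ∎

### 5.3 Proof of Theorem 2

Put $\ell=\log_2(1/\varepsilon)$. Let $d$ be the largest nonnegative integer with $\varepsilon s\,2^{d^2+C_0d}<1$, or let $d=0$ if there is none. Then $d\le\sqrt\ell$. Since $d+1$ violates the inequality,
$$s\,2^{d^2}\ge\varepsilon^{-1}2^{-O(\sqrt\ell)}.\tag{10}$$

Suppose first that $d\ge\ell^{1/4}$. Then $d$ is large when $\varepsilon_0$ is small, and $s\le2^\ell\le2^{d^4}$. By Lemma 8 and (10), ratio $1-\varepsilon$ requires maximum degree greater than
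$$(s2^{d^2})^2\,2^{-C_0d}\ge\varepsilon^{-2}2^{-O(\sqrt\ell)}.$$

If instead $d<\ell^{1/4}$, then (10) gives $1/p\ge s\ge\varepsilon^{-1}2^{-O(\sqrt\ell)}$. In this case the bound $1/(12\varepsilon p)$ of Section 5.1 is already at least $\varepsilon^{-2}2^{-O(\sqrt\ell)}$.

Thus each of the two terms in Theorem 2 is, up to a constant factor, a lower bound for some graph. The graph that gives the larger term proves the theorem. ∎

## References

1. S. Assadi and A. Bernstein. Towards a unified theory of sparsification for matching problems. SOSA 2019.
2. S. Assadi, S. Khanna and Y. Li. The stochastic matching problem: Beating half with a non-adaptive algorithm. EC 2017. arXiv:1705.02280.
3. A. Azarmehr, S. Behnezhad, A. Ghafari and R. Rubinfeld. Stochastic matching via in-n-out local computation algorithms. STOC 2025. arXiv:2411.08805.
4. A. Blum, J. Dickerson, N. Haghtalab, A. Procaccia, T. Sandholm and A. Sharma. Ignorance is almost bliss: Near-optimal stochastic matching with few queries. EC 2015.
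5. S. Behnezhad. Stochastic matching with polynomial degree. arXiv:2611.03367, 2026.
6. S. Behnezhad and M. Derakhshan. Stochastic weighted matching: $(1-\varepsilon)$ approximation. FOCS 2020.
7. S. Behnezhad, M. Derakhshan and M. Hajiaghayi. Stochastic matching with few queries: $(1-\varepsilon)$ approximation. STOC 2020.
8. S. Behnezhad, A. Farhadi, M. Hajiaghayi and N. Reyhani. Stochastic matching with few queries: New algorithms and tools. SODA 2019.
9. M. Derakhshan and M. Saneian. Query efficient weighted stochastic matching. ICALP 2025.
10. N. Alon, A. Moitra and B. Sudakov. Nearly complete graphs decomposable into large induced matchings and their applications. STOC 2012.
11. J. Beck and T. Fiala. "Integer-making" theorems. *Discrete Applied Mathematics* 3 (1981).
12. F. Behrend. On sets of integers which contain no three terms in arithmetical progression. *Proceedings of the National Academy of Sciences* 32 (1946).
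13. S. Chatterjee. A new method of normal approximation. *Annals of Probability* 36 (2008).
14. E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld and A. Samorodnitsky. Monotonicity testing over general poset domains. STOC 2002.
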